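# Rigidity and soliton resolution without symmetry for the quintic wave equation with variable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the energy-critical wave equation in three space dimensions with an obstacle, a compactly supported perturbation of the metric, and a short-range potential. None of these is assumed small or symmetric. In every non-trapping geometry we prove that a solution with precompact trajectory is stationary. If, in addition, no set of rays of positive measure refocuses at a point, every finite-energy solution of the defocusing equation decomposes into free radiation and a part that converges to the set of steady states. This gives large-data scattering for all such obstacles and metrics, and non-radial soliton resolution for the defocusing equation with a potential.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a connected open set with smooth boundary. Its complement, possibly empty, lies in a ball $B_{R_0}$ with $R_0\ge2$. Let $g$ be a smooth Riemannian metric on $\mathbb R^3$ that is Euclidean outside $B_{R_0}$. Let $V$ be real and measurable, with $|V(x)|\le C\langle x\rangle^{-2-\delta}$ for some $\delta\in(0,1]$. We consider real solutions of
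$$u_{tt}-\Delta_gu+Vu+\iota u^5=0,\qquad u|_{\partial\Omega}=0,\qquad \iota=\pm1. \tag{1.1}$$

Write $\vec u=(u,u_t)$, $\mathcal H=\dot H^1_0\times L^2(\Omega,g)$ and $\mathcal H_0=\dot H^1\times L^2(\mathbb R^3)$. Functions on $\Omega$ are extended by zero. A *solution* satisfies $\vec u\in C_t\mathcal H$ and $u\in L^5_{t,\mathrm{loc}}L^{10}_x$. A *steady state* is a time-independent solution. A *free wave* is a finite-energy solution of the linear Euclidean wave equation on $\mathbb R^3$.

### Previous results

Let $\iota=1$. In Minkowski space all solutions scatter, by Bahouri–Shatah [BS] and Bahouri–Gérard [BG].

* **Metrics.** Looi and Tohaneanu [LT] proved scattering for small asymptotically flat perturbations, which may depend on time. Dodson and Looi [DL] obtained quantitative bounds, again for small perturbations.

* **Obstacles.** Solutions are global [BLP]. Scattering is known for star-shaped obstacles [BSS] and some generalizations. Lafontaine and Laurent [LL] proved it outside two suitably aligned strictly convex obstacles. They describe the conjecture that it holds outside every non-trapping obstacle as out of reach of current techniques. Under condition (NF) below, they reduce the conjecture to the non-existence of nonzero solutions with precompact trajectory.

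* **Potentials.** With a potential there may be many steady states. Jia, Liu and Xu [JLX] proved soliton resolution for radial solutions with generic radial potentials. Jia, Liu, Schlag and Xu [JLSX] constructed the center-stable manifolds without symmetry. They left the non-radial resolution open, noting that no effective monotonicity formula is known.

### New results

A *ray* is a unit-speed generalized geodesic in the sense of Melrose–Sjöstrand [MS]. If $\Omega=\mathbb R^3$, it is a geodesic of $g$. We use two conditions.

**(NT) Non-trapping.** For each $R$, the rays contained in $B_R$ have bounded length.

**(NF) No refocusing.** For all $x,y\in\overline\Omega$ and $s>0$, the initial directions of the rays of length $s$ from $x$ to $y$ form a null subset of the unit sphere.

Condition (NF) is Assumption 1.3 of [LL]. It allows conjugate points and caustics. When $\Omega=\mathbb R^3$, it can fail only if some map $\omega\mapsto\exp_x(s\omega)$ is constant to infinite order at a point of the sphere.

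**Theorem 1 (rigidity).** *Assume (NT), and let $\iota=\pm1$. If $u$ solves (1.1) on $\mathbb R$ and $\{\vec u(t):t\in\mathbb R\}$ is precompact in $\mathcal H$, then $u$ is a steady state.*

**Theorem 2 (resolution).** *Assume (NT) and (NF), and let $\iota=1$. Every maximal solution $u$ is global. There are a free wave $u_L$ and a nonempty compact connected set $\Sigma_u$ of steady states such that*
$$\lim_{t\to+\infty}\ \inf_{Q\in\Sigma_u}\|\vec u(t)-\vec u_L(t)-(Q,0)\|_{\mathcal H_0}=0 .$$
*In particular, if there are only finitely many steady states, then $\vec u(t)-\vec u_L(t)$ converges to one of them.*

**Corollary 3.** *Let $\iota=1$.*

1. *Assume (NT), (NF) and $-\Delta_g+V\ge0$. Then every solution scatters to a free wave. If $g$ is Euclidean and $V=0$, then $\|u\|_{L^5(\mathbb R;L^{10})}$ is bounded in terms of the energy.*
2. *Let $\Omega=\mathbb R^3$ and let $g$ be Euclidean. Then Theorem 2 holds for every $V$. For $V$ in an open dense subset of $\langle x\rangle^{-2-\delta}C_b(\mathbb R^3)$, every solution scatters to a single steady state. That state is stable unless the data lie on one of finitely many $C^1$ manifolds of positive codimension.*

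*Proof.* In (1), testing the stationary equation against $Q$ gives $Q=0$. The uniform bound follows from Theorem 1 and [LL, Theorem 1.6], which derives it from the absence of nonzero precompact solutions.

In (2), conditions (NT) and (NF) are trivial. By [JLSX, Theorem 1.1 and its footnote], generic potentials have finitely many steady states, and the data scattering to an unstable one form a $C^1$ manifold of positive codimension. ∎

Thus the rigidity problem of [LL] is solved for all non-trapping obstacles, and the scattering conjecture is proved under (NF). We do not remove (NF) from Theorem 2. Our metrics are large but static and Euclidean near infinity, so our results do not contain those of [LT].

### Method

The main new ingredient is a Liouville theorem at spatial infinity (Proposition 8). A difference $u(t+h)-u(t)$ has time mean zero. If its low time frequencies are removed, the absence of radiation improves its spatial decay. A Carleman estimate makes this improvement uniform in the frequency cutoff. Iteration gives decay faster than every power, and then vanishing near infinity. No Morawetz multiplier adapted to $(\Omega,g,V)$ is needed.

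Several ideas come from earlier work.

* The Carleman weight is that of Alexakis–Shao [AS2]. Alexakis–Schlue [AS1] deduced stationarity from unique continuation at infinity for the Einstein equations, assuming asymptotic expansions.
* Combining time analyticity with unique continuation follows Hale–Raugel [HR] and Joly–Laurent [JL].
* Exterior cones are used as in [DKM], and asymptotic compactness is in the spirit of [T].

## 2. Preliminaries

Put $r=|x|$, $\partial=(\partial_t,\nabla)$, $P=\partial_t^2-\Delta_g$ and $\Box=\partial_t^2-\Delta$. The corresponding unitary groups on $\mathcal H$ and $\mathcal H_0$ are $S(t)$ and $S_0(t)$. Norms and inner products of pairs are energy norms and inner products, and $\|\cdot\|_{r>R}$ is the energy norm over $\{r>R\}$.

Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is a smooth cutoff equal to $0$ on $B_1$ and $1$ outside $B_2$. Define
$$\Gamma_R(t_0)=\{r>R+|t-t_0|\},\qquad N_R(F)=\sup_{t_0}\|F\|_{L^1L^2(\Gamma_R(t_0))},$$
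$$e_v(R)=\sup_t\big\||\partial v|+|v|/r\big\|_{L^2(r>R)} .$$
The Hardy and Hölder inequalities give
$$N_R(Vv)\lesssim R^{-\delta}\sup_t\|\vec v\|,\qquad \|v\|_{L^5L^{10}}^5\le\|v\|_{L^\infty L^6}\|v\|_{L^4L^{12}}^4. \tag{2.1}$$

Fix a real Schwartz function $\eta(t)$ with $\hat\eta=1$ on $[-1,1]$ and $\operatorname{supp}\hat\eta\subset[-2,2]$. Put $\eta_\ell=\ell^{-1}\eta(\cdot/\ell)$. For any Banach space $X$,
$$\|f-\eta_\ell*f\|_{L^\infty X}\lesssim\ell\,\|f_t\|_{L^\infty X}. \tag{2.2}$$

We use the following known results.

**(A) Strichartz estimates** [BSS]. For Dirichlet solutions and $t_0\in I$,
$$\|\vec v\|_{L^\infty(I;\mathcal H)}+\|v\|_{(L^5L^{10}\cap L^4L^{12})(I)}\le C_{|I|}\big(\|\vec v(t_0)\|+\|Pv\|_{L^1(I;L^2)}\big).$$
This gives the usual local theory for (1.1), including continuous dependence and continuation while the $L^5L^{10}$ norm is finite. The Euclidean estimates are global. By finite speed of propagation they hold on $\Gamma_R(t_0)$ for $R\ge R_0$, and on its truncations in time, with a uniform constant.

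**(B) The Euclidean problem** [BG]. Solutions of $\Box U+U^5=0$ are global and scatter in both directions. Their $L^5L^{10}$ norms are bounded in terms of the energy. By standard perturbation theory (see [LL, §2]), such a bound persists under a forcing term that is sufficiently small in $L^1L^2$.

**(C) Lax–Phillips theory** [LP]. There is a unitary map $\mathcal H_0\to L^2(\mathbb R\times S^2)$ that turns $S_0(t)$ into translation to the right by $t$. For $R\ge0$, the functions supported in $\pm[R,\infty)\times S^2$ correspond to
$$D^R_\pm=\{f:\ S_0(t)f=0\text{ for }r<R\pm t,\ \pm t\ge0\}.$$
For $R\ge R_0$ these are orthogonal subspaces of $\mathcal H$, on which $S(t)=S_0(t)$ for $\pm t\ge0$. Let $\Pi_\pm$ be the orthogonal projections onto them. Put $\Pi_0=1-\Pi_+-\Pi_-$ and $Z(t)=\Pi_0S(t)\Pi_0$. Under (NT),
$$\|Z(t)\|\le C_Re^{-c_Rt}\qquad(t\ge0);$$
see [LP, MS, Ral, V]. If $f$ is supported in $B_R$, then $S(t)f=Z(t)f$ in $B_R$, so local energy decays exponentially.

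**(D) Unique continuation** (Tataru, Robbiano–Zuily, Hörmander; we use [LLe, Theorem 6.1]). Let $D$ be a smooth bounded connected domain, and let $W(t,x)$ be bounded and analytic in $t$. Suppose a finite-energy Dirichlet solution of $Pv+Wv=0$ on $\mathbb R\times D$ vanishes on $\mathbb R\times O$, with $O$ open and nonempty. Then $v=0$.

**(E) Refined Sobolev inequality** [PP]. With $m(f;x,\lambda)=\lambda^{-1}\|f\|_{L^2(B(x,\lambda))}$,
$$\|f\|_6\lesssim\|\nabla f\|_2^{1/3}\sup_{x,\lambda}m(f;x,\lambda)^{2/3}.$$
Consider a bounded family in $\dot H^1$. If $m\to0$ uniformly as $|x|+\lambda\to\infty$, applying the inequality to $\chi_Rf$ shows that $\|f\|_{L^6(r>R)}\to0$ uniformly. If also $m\to0$ uniformly as $\lambda\to0$, Rellich's theorem shows that the family is precompact in $L^6$.

**(F) Propagation of singularities** [MS; H, §§24.3, 24.5]. Singularities of Dirichlet solutions of $Pv=0$ propagate along rays. Uniform limits of rays, lifted to the compressed cotangent bundle, are rays.

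We also need three elementary lemmas.

**Lemma 4.** *Let $R\ge R_0$ and $T\ge0$, and let $v$ be a Dirichlet solution of $Pv=F$. Then*
$$\|\Pi_\pm\vec v(t)\|\le\|\vec v(t\pm T)\|_{r>R+T}+N_R(F), \tag{2.3}$$
$$\Pi_0\vec v(t)=\big(Z(T)+\Pi_0S(T)\Pi_-\big)\vec v(t-T)+\Pi_0\int_{t-T}^tS(t-s)(0,F(s))\,ds. \tag{2.4}$$

*Proof.* If $P\phi=0$, then
$$\tfrac{d}{ds}\langle\vec v,\vec\phi\rangle(s)=\int F\phi_t. \tag{2.5}$$
If $\vec\phi(t)\in D^R_\pm$, then $\phi$ vanishes outside $\Gamma_R(t)$ at times $s$ with $\pm(s-t)\ge0$. This gives (2.3). Duhamel's formula and $\Pi_0S(T)\Pi_+=0$ give (2.4). ∎

**Lemma 5.** *Let $u$ be a global solution, bounded in $\mathcal H$, with $\epsilon_R:=\sup_t\|u\|_{L^6(r>R)}\to0$. Then*
$$\sup_{t_0}\|u\|_{L^5L^{10}(\Gamma_R(t_0))}+N_R(Pu)\to0\qquad(R\to\infty).$$

*Proof.* Let $y(T)$ be the $L^4L^{12}$ norm of $u$ on $\Gamma_R(t_0)\cap\{|t-t_0|<T\}$. By (A) and (2.1), $y\le C+C\epsilon_Ry^4$. Since $y$ is continuous and $y(0)=0$, we get $y\le2C$ for large $R$. Now use (2.1) again. ∎

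For $\theta:\mathbb R^3\to\mathbb R$, write $w_\theta(y)=w(\theta(y),y)$.

**Lemma 6.** *If $\theta$ is 1-Lipschitz and $R\ge2R_0$, then*
$$\|(\chi_Ru)_\theta\|_{\dot H^1}\lesssim e_u(R)+N_{R/2}(Pu).$$

*Proof.* For a free wave $\phi$, the energy flux density through the graph of $\theta$ is
$$\tfrac12|\partial\phi|^2+\phi_t\nabla\theta\cdot\nabla\phi\ \ge\ \tfrac12|\nabla(\phi_\theta)|^2.$$
Hence $\|\phi_\theta\|_{\dot H^1}\le\|\vec\phi\|$.

Let $t_0=\theta(0)$. In Duhamel's formula from $t_0$, the contribution of a time $s>t_0$ is the trace of a free wave on the graph of $\max(\theta,s)$. For $s<t_0$ it is the trace on the graph of $\min(\theta,s)$. The graph of $\theta$ lies in $\overline{\Gamma_0(t_0)}$. Minkowski's inequality and finite speed of propagation therefore give
$$\|w_\theta\|_{\dot H^1}\lesssim\|\vec w(t_0)\|+N_0(\Box w).$$

Take $w=\chi_Ru$. Then $N_0([\Delta,\chi_R]u)\lesssim e_u(R)$. The set $\Gamma_0(t_0)\cap\{r>R\}$ is covered by the two sets $\Gamma_{R/2}(t_0\pm R/2)$, which controls $\chi_RPu$. ∎

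## 3. A Liouville theorem at infinity

Let $\Gamma=\{|t|<r\}$ and $\rho=(r^2-t^2)^{1/2}$.

**Lemma 7.** *Let $s>0$. Suppose that $f=0$ for $r\le2$, and that $r^sf$ and $r^{s+1}\Box f$ belong to $L^2(\{|t|<r+1\})$. Then*
$$s\left\|\frac{\rho^{s-1}f}{\log r}\right\|_{L^2(\Gamma)}\le\|\rho^{s+1}\Box f\|_{L^2(\Gamma)}. \tag{3.1}$$

*Proof.* First let $f\in C_c^\infty(\Gamma\cap\{r>1\})$. Write $(t,x)=e^y\sigma$, with $\sigma$ on the hyperboloid $\{\rho=1\}$. Then
$$dt\,dx=\rho^4\,dy\,d\sigma,\qquad -\Box=\rho^{-2}(\partial_y^2+2\partial_y+\Lambda).$$
Here $\Lambda$ is the wave operator of the hyperboloid. It is symmetric in $L^2(d\sigma)$ and independent of $y$. For $\psi=\rho^{s+1}f$ we obtain
$$-\rho^{s+3}\Box f=\psi_{yy}-2s\psi_y+(s^2-1+\Lambda)\psi .$$
Multiply by $\psi_y$ and integrate. Only the middle term on the right survives, so
$$2s\|\psi_y\|_{L^2(dy\,d\sigma)}\le\|\rho^{s+1}\Box f\|_{L^2(\Gamma)}.$$
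For fixed $\sigma$, the quantity $\log r-y$ is constant, and $\psi=0$ when $\log r\le0$. Hardy's inequality in $y$ gives $\|\psi/\log r\|\le2\|\psi_y\|$. This proves (3.1) for such $f$.

Next let $f\in C_c^\infty(\{r>1\})$, and cut off the region $\rho\lesssim\epsilon$. Since $\rho\partial_\rho=t\partial_t+x\cdot\nabla$, the commutator is $O(\epsilon^{-2})$ on a set of measure $O(\epsilon^2)$. Its weighted norm is $O(\epsilon^s)$, so Fatou's lemma gives (3.1).

In general, mollify $f$ in spacetime. The mollified function also satisfies $r^s\partial f\in L^2(\Gamma)$, so a cutoff at $r\sim R$ produces an error that tends to zero as $R\to\infty$. Finally remove the mollification. ∎

**Proposition 8.** *Let $f\in L^\infty(\mathbb R;L^2(\mathbb R^3))$ vanish for $r\le2$, with $\vec f$ bounded and continuous in $\mathcal H_0$. Suppose that*

1. *$e_f(R)\to0$ as $R\to\infty$;*
2. *$|\Box f|\le Cr^{-2-\delta}|f|+G$, where $G\in L^\infty L^2$ is supported in $\{r\le R_1\}$;*
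3. *$\eta_\ell*f\to0$ in distributions as $\ell\to\infty$.*

*Then $f=0$ for $r>R_1$.*

*Proof.* We first show that, for every $k\ge0$,
$$\sup_t\|f(t)\|_{L^2(r>R)}\le C_kR^{-k}\qquad(R\ge1). \tag{3.2}$$
This holds for $k=0$. Assume it for some $k$. Let $w$ be the projection of $f-\eta_\ell*f$ onto spherical harmonics of degree at most $L$. By hypothesis 2,
$$\sup_t\big(\|\Box f\|_{L^2(r>R)}+\|\Box w\|_{L^2(r>R)}\big)\le CR^{-k-2-\delta}, \tag{3.3}$$
with $C$ independent of $\ell$ and $L$.

*Step 1: decay of $w$, with constants depending on $\ell$ and $L$.* Let $r^{-1}\psi(t,r)Y$ be a component of $w$, where $Y$ is a normalized spherical harmonic of degree $j$. Then
$$\psi_{tt}-\psi_{rr}=h-j(j+1)r^{-2}\psi,$$
where $\|h(t)\|_{L^2(R,\infty)}$ obeys the bound in (3.3).

Put $\epsilon(R)=\sup_t\|(\psi_t,\psi_r)\|_{L^2(R,\infty)}$. This is nonincreasing, and it tends to zero by hypothesis 1. Since $\eta_{2\ell}*\psi=0$, (2.2) gives
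$$\sup_t\|\psi\|_{L^2(R,\infty)}\lesssim\ell\,\epsilon(R).$$
Integrate the transport equations for $\psi_t\mp\psi_r$ along $t\mp r=\text{const}$ out to $r=\infty$. The terms at infinity vanish because $\epsilon\to0$. Therefore
$$\epsilon(R)\lesssim\int_R^\infty\big(\sigma^{-k-2-\delta}+C_{\ell,L}\,\sigma^{-2}\epsilon(\sigma)\big)\,d\sigma\lesssim R^{-k-1-\delta}+C_{\ell,L}\frac{\epsilon(R)}R .$$
For large $R$ the last term can be absorbed. Hence
$$\sup_t\|w\|_{L^2(r>R)}\le C_{\ell,L}R^{-k-1-\delta}. \tag{3.4}$$

*Step 2: a uniform bound.* Put $s=k+(1+\delta)/2$. By (3.3) and (3.4), the squared $L^2$ norms of $r^sw$ and $r^{s+1}\Box w$ on $\{r\sim R,\ |t-t_0|<r+1\}$ are $O(R^{-\delta})$. These bounds are summable over dyadic $R$, so Lemma 7 applies to every time translate of $w$.

The right side of (3.1) is bounded using (3.3) alone, and hence uniformly in $\ell$, $L$ and $t_0$. On
$$\mathcal Q=\{|t-t_0|<R/4,\ R/2<r<4R\}$$
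we have $\rho\sim R$. Thus $\|w\|_{L^2(\mathcal Q)}\le CR^{1-s}\log R$ for $R\ge4$. Let $L\to\infty$ and then $\ell\to\infty$. By hypothesis 3, the same bound holds for $f$.

*Step 3: return to fixed times.* Let $\zeta$ be a cutoff adapted to $\mathcal Q$, equal to $1$ on $\{t=t_0,\ R\le r\le2R\}$. We have
$$\Box(\zeta f)=\zeta\Box f-f\Box\zeta+2\partial_t(\zeta_tf)-2\nabla\cdot(f\nabla\zeta).$$
In Duhamel's formula, move the outer derivatives onto the propagator $\sin(t|D|)/|D|$. Its norm on $L^2$ is at most $|t|$, and its first derivatives have norm at most $1$. This gives
$$\|f(t_0)\|_{L^2(R<r<2R)}\lesssim R^2\sup_t\|\Box f\|_{L^2(r>R/2)}+R^{-1/2}\|f\|_{L^2(\mathcal Q)}\lesssim R^{-k-\delta/2}\log R .$$
So (3.2) holds with $k+\delta/3$ in place of $k$. By induction it holds for all $k$.

*Step 4: vanishing.* Lemma 7 now applies to $f$ for every $s\ge1$, and both sides are finite. Since $\rho^2r^{-2-\delta}\lesssim1/\log r$, hypothesis 2 gives
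$$(s-C)\|\rho^{s-1}f/\log r\|_{L^2(\Gamma)}\le CR_1^{s+1},$$
with $C$ independent of $s$. Letting $s\to\infty$ shows that $f=0$ where $\rho>R_1$. Translating in time finishes the proof. ∎

## 4. Proof of Theorem 1

By precompactness, $e_u(R)\to0$ and Lemma 5 applies.

**Step 1: regularity.** By the local theory, the translates $u(t_0+\cdot)$ form a precompact subset of $L^5([0,1];L^{10})$. So the $L^5L^{10}$ norm of $u\mathbf 1_{|u|>K}$ on unit time intervals tends to zero uniformly as $K\to\infty$.

Let $v=u(\cdot+h)-u$, and put
$$A=\sup_t\|\vec v(t)\|,\qquad B=\sup_{t_0}\|v\|_{L^5([t_0,t_0+1];L^{10})}.$$
Both are finite. We have $\|v\|_{L^\infty L^2}\lesssim|h|$ and
$$|Pv|\lesssim\big(|V|+u^4+u(\cdot+h)^4\big)|v|. \tag{4.1}$$
Hence, for every $\epsilon>0$, the $L^1L^2$ norm of $Pv$ on a unit interval is at most $\epsilon B+C_\epsilon|h|$. By (A), $B\lesssim A+|h|$.

Next, (4.1), (2.1), Lemma 5 and the Strichartz estimate on $\Gamma_R(t_0)$ give $N_R(Pv)\le o_R(1)A$, uniformly in $h$. Letting $T\to\infty$ in (2.3) gives $\|\Pi_\pm\vec v\|\le N_R(Pv)$. By (2.4), for integer $T\ge1$,
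$$A\le o_R(1)A+\|Z(T)\|A+T(\epsilon B+C_\epsilon|h|).$$
Choose $R$ large, then $T$ large, then $\epsilon$ small. We obtain $A+B\lesssim|h|$.

Thus $u_t\in L^\infty H^1$ and $u_{tt}\in L^\infty L^2$. Also $u$ and $u_t$ are bounded in $L^5L^{10}$ on unit intervals, so $u\in L^\infty L^{10}$. The equation now gives $\Delta_gu\in L^\infty L^2$. By elliptic regularity, $\nabla u\in L^\infty H^1$, and $u$ is bounded and continuous.

**Step 2: the bound $|u|\lesssim\langle x\rangle^{-1}$.** We use Kirchhoff's formula and Hardy's inequality on cones, as in Rauch [Rau]. Let
$$w=\chi_Ru,\qquad q=\mathbf 1_{r>R}|V|+(\chi_{R/2}u)^4,\qquad G=[\Delta,\chi_R]u.$$
Then $|\Box w|\le q|w|+|G|$. The Hardy and Sobolev inequalities give $\int f^4|y-z|^{-1}dy\lesssim\|\nabla f\|_2^4$. By Lemmas 5 and 6 and the decay of $V$, we can therefore fix $R$ so large that
$$\frac1{4\pi}\int\frac{q(t-|x-y|,y)}{|y-z|}\,dy\le\frac14\qquad\text{for all }t,x,z.$$
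Define the positive operator
$$\mathcal Kf(t,x)=\frac1{4\pi}\int\frac{(qf)(t-|x-y|,y)}{|x-y|}\,dy.$$
Then $\mathcal K1\le\frac14$. Also $\mathcal K(r^{-1})\le\frac12r^{-1}$, because
$$\frac{|x|}{|x-y||y|}\le\frac1{|y|}+\frac1{|x-y|}.$$

The function $G$ has compact spatial support, and $G,G_t\in L^\infty L^2$. So its traces on light cones are bounded in $L^2$, and the retarded potential of $|G|$ is $O(\langle x\rangle^{-1})$.

Write Duhamel's formula for $w$ from time $-T$. By precompactness, $S_0(t+T)\vec w(-T)\rightharpoonup0$ as $T\to\infty$. Hence $|w|\le Cr^{-1}+\mathcal K|w|$. Since $w$ is bounded, iteration gives $|w|\le2Cr^{-1}$.

**Step 3: stationarity near infinity.** Apply Proposition 8 to $f=\chi_{R_0}(u(\cdot+h)-u)$. Hypothesis 1 follows from precompactness. Hypothesis 2, with $R_1=2R_0$, follows from (4.1) and Step 2. Hypothesis 3 holds because $u$ is bounded and $\|\eta_\ell(\cdot+h)-\eta_\ell\|_{L^1}\to0$. Thus
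$$u_t=0\quad\text{for }r>2R_0. \tag{4.2}$$

**Step 4: analyticity in time.** Let $D=\Omega\cap B_{3R_0}$, and define the complex Banach spaces
$$\mathcal A=\{z:\ \partial_t^jz\in L^\infty(\mathbb R;H^{2-j}(D)),\ j=0,1,2\},\qquad\mathcal B=W^{1,\infty}(\mathbb R;L^2(D)).$$
By Sobolev embedding $\mathcal A$ is an algebra. By Step 1, $u\in\mathcal A$.

For $F\in\mathcal B$, let $\mathcal GF$ be the first component of
$$\int_{-\infty}^tS(t-s)(0,\mathbf 1_DF(s))\,ds.$$
By (C), the integral converges in $H^1\times L^2(\Omega\cap B_{4R_0})$, uniformly in $t$. The operator $\mathcal G$ commutes with time translations, and $P\mathcal GF=\mathbf 1_DF$. Elliptic regularity then shows that $\mathcal G:\mathcal B\to\mathcal A$ is bounded.

Put $a=\eta_\ell*u$ and $z=u-a$. Their $\mathcal A$ norms are at most some $K$ independent of $\ell$. By (4.2), $z$ and $Pz$ are supported in $\{r\le2R_0\}$. Duhamel's formula and local energy decay give
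$$z=\mathcal F(a+z),\qquad\text{where}\quad\mathcal F(b)=-\mathcal G(1-\eta_\ell*)(Vb+\iota b^5).$$
By (2.2), the polynomial map $\mathcal F:\mathcal A\to\mathcal A$ has size and Lipschitz constant $O(\ell)$ on bounded sets. Fix $\ell$ small. For $\|b\|_{\mathcal A}<2K$, the map $z\mapsto\mathcal F(b+z)$ is then a contraction of the closed ball of radius $K$. Its fixed point $z[b]$ is holomorphic in $b$.

Since $\hat\eta$ has compact support, $\zeta\mapsto a(\cdot+\zeta)$ is entire with values in $\mathcal A$. Hence
$$\zeta\mapsto a(\cdot+\zeta)+z[a(\cdot+\zeta)]$$
is holomorphic near $0$. For real $\zeta$ it equals $u(\cdot+\zeta)$, by uniqueness of the fixed point. So $u$ extends to a bounded holomorphic function of $t$ in a strip, with values in $H^2(D)\subset C(\overline D)$.

**Step 5.** The function $v=u_t$ is a finite-energy Dirichlet solution of $Pv+(V+5\iota u^4)v=0$ on $\mathbb R\times D$. It vanishes for $2R_0<r<3R_0$. By (D), $v=0$. ∎

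## 5. Concentration at small scales

From now on $\iota=1$, conditions (NT) and (NF) hold, and $u$ is a maximal solution. Since $V\in L^{3/2}$, conservation of energy gives $\|\vec u(t)\|\le M$. Constants may depend on $M$.

A *frame* is a sequence $(t_n,x_n,\lambda_n)$ with $\lambda_n>0$. The rescalings of a function $f$ in this frame are
$$\lambda_n^{1/2}f(t_n+\lambda_nt,\ x_n+\lambda_nx).$$
We pass to subsequences freely. If $\lambda_n\to0$, a *concentrating wave* is a sequence of Dirichlet solutions of $P\phi_n=0$ whose rescaled Cauchy data at $t=0$ converge strongly in $\mathcal H_0$.

The next lemma is the only place where (NF) is used. For Euclidean obstacles, results of this kind appear in [GG, LL].

**Lemma 9.** *Let $\phi_n$ be a concentrating wave. If $s_n$ is bounded and $|s_n|/\lambda_n\to\infty$, then $\|\phi_n(t_n+s_n)\|_6\to0$.*

*Proof.* We may assume $t_n=0$ and $0<s_n\to s$. By energy conservation it suffices to treat a dense set of limiting data. If $|x_n|\to\infty$, finite speed of propagation reduces the claim to Euclidean dispersion. So let $x_n\to x\in\overline\Omega$. We treat $x\in\partial\Omega$. The interior case is the same, with no reflection and with $\beta=0$ below.

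Take boundary normal coordinates $z$ centered at $x$, with $\Omega=\{z_3>0\}$ and $g(0)=I$. Extend the metric evenly to a Lipschitz metric on $\mathbb R^3$, with wave operator $\tilde P$. By density, we may assume that for small times
$$\phi_n(t,z)=\psi_n(t,z_1,z_2,z_3)-\psi_n(t,z_1,z_2,-z_3).$$
Here $\tilde P\psi_n=0$, with data $(\lambda_n^{-1/2}\varphi_0,\lambda_n^{-3/2}\varphi_1)((z-z_n)/\lambda_n)$, where $\varphi_0,\varphi_1\in C_c^\infty$ and $z_n\to0$. Conservation of the $L^2\times\dot H^{-1}$ norm and the embedding $L^{6/5}\subset\dot H^{-1}$ give
$$\|\phi_n(t)\|_2+\|\psi_n(t)\|_2\lesssim\lambda_n. \tag{5.1}$$

Let $\epsilon_n=t+|z_n|+\lambda_n/t$ be small. On the support of $\psi_n(t)$ we have $|z-z_n|\le t(1+C\epsilon_n)$. Use the multiplier $(t\partial_t+(z-z_n)\cdot\nabla+1)\psi_n$. For constant coefficients it gives a conservation law. Here the bulk error is $O(|z-z_n||\partial\psi_n|^2)$. With (5.1), this yields
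$$\int|\partial\psi_n|^2+2\,\partial_t\psi_n\,\frac{z-z_n}t\cdot\nabla\psi_n\ dz=O(\epsilon_n).$$
Completing the square and using the support bound gives
$$\Big\|\nabla\psi_n+\frac{z-z_n}t\,\partial_t\psi_n\Big\|_2^2+\big\||\partial_t\psi_n|-|\nabla\psi_n|\big\|_2^2\lesssim\epsilon_n. \tag{5.2}$$

*Case $s=0$.* Suppose $\|\psi_n(s_n)\|_6\not\to0$. By (E) and (5.1), the rescalings of $\psi_n(s_n)$ about some points $y_n$, at scales $\mu_n\lesssim\lambda_n$, have a nonzero weak limit $f\in\dot H^1$. Since $\mu_n/s_n\to0$, (5.2) shows that $\nabla f$ is everywhere a multiple of the constant vector $\lim(y_n-z_n)/s_n$. This is impossible for nonzero $f\in L^6$.

*Case $s>0$.* If the claim fails, we obtain in the same way a nonzero weak limit $f$ of rescalings of $\phi_n(s_n)$, about points $y_n\to y$ and at scales tending to zero.

Let $K\subset S^2$ consist of the equator $\{\omega_3=0\}$ and the initial directions of rays of length $s$ from $x$ to $y$, symmetrized under $\omega\mapsto-\omega$ and $\omega_3\mapsto-\omega_3$. By (F) and (NF), $K$ is compact and null. Given $\epsilon>0$, choose a smooth $a:S^2\to[0,1]$ with the same symmetries, equal to $1$ near $K$, such that $\|a(D)(\varphi_0,\varphi_1)\|_{\mathcal H_0}\le\epsilon$.

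Calderón's commutator estimate [C] states that
$$\|[b,a(D)]\partial_jh\|_2\le C_a\|\nabla b\|_\infty\|h\|_2.$$
It gives $\|\tilde Pa(D)\psi_n\|_2\le C_a$. So at a small fixed time $\tau>0$,
$$\|a(D)\partial\psi_n(\tau)\|_2\le C\epsilon+C_a\tau. \tag{5.3}$$

Let $\beta(z_3)$ be an even cutoff, equal to $1$ near $0$ and supported in $|z_3|<\tau^2$. By (5.2), $\limsup_n\|\beta\partial_3\psi_n(\tau)\|_2\lesssim\tau^{1/2}$. Since $a=1$ near the equator, $(1-a(D))\partial_j=b_j(D)\partial_3$ with $b_j$ smooth and homogeneous of degree zero. By (5.1) and Calderón's estimate, $[\beta,b_j(D)]\partial_3\psi_n\to0$ in $L^2$. Together with (5.2) and (5.3), this gives
$$\limsup_n\|\beta\,\partial\psi_n(\tau)\|_2\le C\epsilon+C_a\tau^{1/2}.$$

Choose a cutoff $\zeta\in C_c^\infty(\{z_3>0,\ |z|<3\tau\})$ equal to $1-\beta$ on $\{z_3>0,\ |z|\le2\tau\}$. Define a bounded operator $B$ on $\mathcal H$ by cutting off to the coordinate patch, extending oddly, and applying $\zeta(1-a(D))$. We have shown that
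$$\limsup_n\|\vec\phi_n(\tau)-B\vec\phi_n(\tau)\|\le C\epsilon+C_a\tau^{1/2}. \tag{5.4}$$

For small $\tau$, no ray of length $s-\tau$ that starts in $\operatorname{supp}\zeta$ with codirection in $\operatorname{supp}(1-a)$ ends at $y$. Indeed, these directions are uniformly transversal to the boundary. A limit of such rays as $\tau\to0$ would be a ray of length $s$ from $x$ to $y$ with initial direction outside $K$.

By (F), there is a fixed neighborhood of $(s-\tau,y)$ on which $S(\cdot)Bh$ is smooth up to the boundary for every $h\in\mathcal H$. By the closed graph theorem, the resulting map from $\mathcal H$ to $C^1$ of a smaller neighborhood is compact. Since $\vec\phi_n(\tau)\rightharpoonup0$, the term $B\vec\phi_n(\tau)$ contributes nothing to $f$. Thus (5.4) gives $\|\nabla f\|_2\le C\epsilon+C_a\tau^{1/2}$. Letting $\tau\to0$ and then $\epsilon\to0$ gives $f=0$, a contradiction. ∎

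We now trace a nonlinear concentration backward in time.

**Lemma 10.** *Let $I_n=[a_n,b_n]$ have bounded length, with $\sup_n\|u\|_{L^5L^{10}(I_n)}<\infty$. Suppose that $t_n\in I_n$, $\lambda_n\to0$, $\lambda_n\lesssim|I_n|$ and $m(u(t_n);x_n,\lambda_n)\ge\epsilon$. Then, along a subsequence:*

1. *On the limit of the rescaled intervals, the rescalings of $u$ converge locally in $C_tL^2_x$ to a function $U$ with $\|U\|_{L^5L^{10}}\le C$.*
2. *There is a concentrating wave in this frame with $\|\vec\phi_n\|\to1$ and $\liminf_n\langle\vec u,\vec\phi_n\rangle(a_n)\ge c\epsilon$.*

*The constants $c$ and $C$ depend only on $M$ and the coefficients.*

*Proof.* The rescaled domains converge to $\mathbb R^3$ or a half-space. The metrics converge to a constant metric, and the potentials to zero. By Arzelà–Ascoli and Rellich, the rescaled solutions converge locally in $C_tL^2_x$. Their Cauchy data converge weakly, locally uniformly in time.

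The limit $U$ has bounded energy, lies in $L^5L^{10}$, and solves the limiting Dirichlet problem. After a linear change of variables and an odd reflection, (B) applies. So $U$ extends globally, scatters, and satisfies (1). Since $m(U(0);0,1)\ge\epsilon$, energy conservation gives $\|\vec U(t)\|\ge c\epsilon$ for all $t$.

Let $\alpha=\lim(t_n-a_n)/\lambda_n\in[0,\infty]$. Let $\Phi$ be the linear wave on the limiting domain whose data at time $-\alpha$ are $\vec U(-\alpha)/\|\vec U(-\alpha)\|$. If $\alpha=\infty$, take instead the normalized wave to which $U$ scatters backward. Choose a concentrating wave $\phi_n$ with limiting data $\vec\Phi(0)$. Its rescalings converge weakly to $\Phi$. By energy conservation they converge strongly, locally uniformly in time. This proves (2) when $\alpha<\infty$.

If $\alpha=\infty$, we obtain instead
$$\lim_{A\to\infty}\lim_n\langle\vec u,\vec\phi_n\rangle(t_n-A\lambda_n)\ge c\epsilon.$$
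By (2.5),
$$\frac d{dt}\Big(\langle\vec u,\vec\phi_n\rangle+\int(u^5+Vu)\phi_n\Big)=\int(5u^4+V)u_t\phi_n .$$
On $[a_n,t_n-A\lambda_n]$, Lemma 9 shows that $\limsup_n\|\phi_n\|_{L^\infty L^6}\to0$ as $A\to\infty$. By (A) and (2.1), the same holds in $L^5L^{10}$. The correction term on the left is $O(\|\phi_n\|_6)$. The right side is bounded by a constant times
$$\|u\|_{10}^4\|\phi_n\|_{10}+\|V\|_3\|\phi_n\|_6.$$
Integrating over this interval proves (2). ∎

**Proposition 11.** *The solution $u$ is global, and $\sup_t\|u\|_{L^5([t,t+1];L^{10})}<\infty$.*

*Proof.* Suppose that $K$ is an integer and that there are intervals $I_n$ with $|I_n|\to0$ and $\|u\|^5_{L^5L^{10}(I_n)}=K$. It suffices to bound $K$ in terms of $M$. Following Bourgain [B], split $I_n$ into $K$ intervals on which the norm equals $1$.

Let $I$ be one of them. By (A), $\|u\|_{L^4L^{12}(I)}\le C$. Let $u_\mu$ be the average of $u$ over balls of radius $\mu=C_1|I|$. For large $C_1$,
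$$\|u_\mu\|_{L^5L^{10}(I)}\le C(|I|/\mu)^{1/5}\le\tfrac12.$$
By (2.1) and (E), there are $t\in I$, $x$ and $\lambda$ with $m((u-u_\mu)(t);x,\lambda)\ge c$. Since $\|u-u_\mu\|_2\lesssim\mu$, we have $\lambda\lesssim|I|$. By Minkowski's inequality, after moving $x$ we have $m(u(t);x,\lambda)\ge\epsilon$, with $\epsilon=\epsilon(M)>0$. Since $\|u_t\|_2\lesssim1$, the lower bound $\epsilon/2$ persists on a subinterval of $I$ of length $c\lambda$.

We thus obtain $K$ frames. Call two frames *equivalent* if
$$|\log(\lambda_n/\lambda_n')|+\frac{|t_n-t_n'|+|x_n-x_n'|}{\lambda_n}$$
stays bounded. Otherwise we may assume that it tends to infinity. Apply Lemma 10 on $I_n$ to one frame from each class.

By Hölder's inequality, each member of a class gives a time interval on which the limit $U$ has $L^5L^{10}$ norm at least $c$. These intervals have disjoint interiors. By Lemma 10(1), each class has at most $C$ members.

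The concentrating waves $\phi_n,\phi_n'$ of two different classes are asymptotically orthogonal. To see this, assume $\lambda_n\lesssim\lambda_n'$ and rescale $\phi_n$ in the primed frame.

* If $\lambda_n/\lambda_n'\to0$ or $|t_n-t_n'|/\lambda_n'\to\infty$, Lemma 9 shows that the rescalings tend to zero in $L^6$ at all times but at most one. Their weak limit is a linear wave, so it vanishes together with its Cauchy data.
* Otherwise the scales are comparable, the rescaled time difference is bounded, and the centers separate. The weak limit is again zero.

By Lemma 10(2) and Bessel's inequality at the left endpoint of $I_n$, there are at most $C$ classes. Hence $K\le C$. ∎

## 6. The far field

**Proposition 12.** *We have $\sup_{t\in\mathbb R}m(u(t);x,\lambda)\to0$ as $|x|+\lambda\to\infty$. Moreover, for some large $R_2$, the function $w=\chi_{2R_2}u$ has weak limits $S_0(-t)\vec w(t)\rightharpoonup w_\pm$ in $\mathcal H_0$ as $t\to\pm\infty$.*

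*Proof.* **Step 1: bounds on exterior cones.** Take $R_2$ so large that $N_{R_2}(Vu)$ is small. Solve the Euclidean equation $\Box\tilde u+\tilde u^5=-\mathbf 1_{\Gamma_{R_2}(t_0)}Vu$ with data $\vec u(t_0)$. By finite speed of propagation, $\tilde u=u$ on $\Gamma_{R_2}(t_0)$. So (B) gives
$$\sup_{t_0}\|u\|_{(L^5L^{10}\cap L^4L^{12})(\Gamma_{R_2}(t_0))}\le C. \tag{6.1}$$
By Lemma 6, $\|w_\theta\|_6\le C$ for every 1-Lipschitz $\theta$. Also
$$\Box w=-w^5-Vw+G,$$
where $G$ is supported in $\{r\le4R_2\}$ and bounded in $L^1L^2$ on unit time intervals.

**Step 2: limits in the far field do not radiate.** Let $\Phi$ be a free wave with smooth data supported in $B_b$, and put
$$\phi=\lambda^{-1/2}\Phi\big((t-t_0)/\lambda,(x-x_0)/\lambda\big).$$
By Huygens' principle, the support of $\phi$ is covered by the cones $t=t_0+c\pm|x-x_0|$ with $|c|\le b\lambda$. On this support, $|\phi_t|\lesssim\lambda^{-1/2}(\lambda+|x-x_0|)^{-1}$. Apply Hölder's inequality on each cone and integrate in $c$. For $A\ge2b$ this gives
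$$\iint_{|t-t_0|>A\lambda}|w|^5|\phi_t|\lesssim A^{-1/2},\qquad\iint|Vw\phi_t|\lesssim\big\|V(\lambda+|x-x_0|)^{-1/2}\big\|_{6/5}.$$
By the decay of $V$, the last norm is finite and tends to zero as $|x_0|+\lambda\to\infty$.

The support of $\phi$ meets $B_{4R_2}$ during at most two time intervals of length $O(1+\lambda)$. At each time the intersection has volume $O(\min(1,\lambda))$. So $\iint|G\phi_t|$ is finite, and for large $|x_0|+\lambda$,
$$\iint|G\phi_t|\lesssim\frac{(1+\lambda)^{1/2}}{\lambda+|x_0|}.$$

By (2.5) and density, the weak limits $w_\pm$ exist. Furthermore, as $|x_0|+\lambda\to\infty$,
$$\big|\langle\vec w,\vec\phi\rangle(t_0\pm A\lambda)-\langle w_\pm,\vec\phi(0)\rangle\big|\le C_\Phi A^{-1/2}+o(1),$$
uniformly in $t_0$.

Take a frame with $|x_n|+\lambda_n\to\infty$. The corresponding free waves satisfy $\vec\phi_n(0)\rightharpoonup0$, since their parameters diverge. Let $U$ be a weak limit of the rescalings of $w$. It is also the limit of the rescalings of $u$. The last estimate gives
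$$S_0(-t)\vec U(t)\rightharpoonup0\qquad(t\to\pm\infty). \tag{6.2}$$
By Rellich's theorem, it remains to prove that every such $U$ is zero.

**Step 3: the case $|x_n|/\lambda_n\to\infty$.** The rescaled sets $\Gamma_{4R_2}(t_n)$ exhaust spacetime. By (6.1), $U\in L^5L^{10}$ solves $\Box U+U^5=0$. By (B) it scatters in norm, and by (6.2) it scatters to zero. Hence $U=0$.

Consequently, for each $\epsilon>0$ there is $B$ such that
$$m(u(t);x,\lambda)\le\epsilon\quad\text{whenever }|x|\ge B\max(1,\lambda). \tag{6.3}$$

**Step 4: the case $|x_n|\lesssim\lambda_n\to\infty$.** We may take $x_n=0$. Now $U$ has bounded energy and solves $\Box U+U^5=0$ away from the axis $r=0$. By (6.1), it is bounded in $L^5L^{10}\cap L^4L^{12}$ on each $\Gamma_0(t_0)$, uniformly in $t_0$. On that set it agrees with the global solution with data $\vec U(t_0)$. We have no Strichartz bound across the axis, so (B) does not apply directly.

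Let $a=(r^2+\kappa^2)^{1/2}$ with $\kappa>0$. The Morawetz identity is
$$-\frac d{dt}\int U_t\big(\nabla a\cdot\nabla U+\tfrac12U\Delta a\big)=\int a_{jk}U_jU_k-\tfrac14U^2\Delta^2a+\tfrac13U^6\Delta a .$$
It holds across the axis. To see this, insert $\chi_\sigma$ in the multiplier. Since $|\nabla a|\le r/\kappa$, the error is at most
$$C_\kappa\int_{r<2\sigma}\big(|\partial U|^2+U^6+U^2/r^2\big).$$
Its integral over a bounded time interval tends to zero as $\sigma\to0$, by dominated convergence.

The function $a$ is convex, $\Delta^2a\le0$, and $2/a\le\Delta a\le3/a$. Letting $\kappa\to0$ gives
$$\int_{-T}^T\!\int\frac{U^6}r\lesssim\|\vec U(T)\|^2+\|\vec U(-T)\|^2. \tag{6.4}$$
In particular, $U^6/r$ is integrable on spacetime.

We claim that $m(U(t);x,\lambda)\to0$ as $(t,x,\lambda)$ leaves the compact subsets of $\mathbb R^4\times(0,\infty)$. Suppose $m(U(t);x,\lambda)>\epsilon$. By (6.3), $|x|\le B\lambda$. The energy bound and Hölder's inequality then show that the integral of $U^6/r$ over
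$$\{|t'-t|<c\lambda,\ c\lambda<r<(B+1)\lambda\}$$
is at least $c'$, for constants $c,c'>0$ depending on $\epsilon$. Integrability confines $(t,\lambda)$, and hence $x$, to a compact set. This proves the claim.

By (E), $\|U(t)\|_6\to0$ as $|t|\to\infty$, and $\sup_t\|U\|_{L^6(r>R)}\to0$ as $R\to\infty$. On $\Gamma_0(t_0)$, either $|t|$ or $r$ is at least $|t_0|/2$. So (2.1) gives
$$\|U^5\|_{L^1L^2(\Gamma_0(t_0))}\to0\qquad(|t_0|\to\infty).$$
Apply (2.5) to free waves with data in $D^0_\pm$ at time $t_0$, and use (6.2). Since $\mathcal H_0=D^0_+\oplus D^0_-$, we obtain
$$\|\vec U(t_0)\|\le2\|U^5\|_{L^1L^2(\Gamma_0(t_0))}\to0 .$$
Now (6.4) gives $U=0$. ∎

## 7. Proof of Theorem 2

By Proposition 12, (E) and Lemma 5, we have $N_R(Pu)\to0$. Applying (2.3) with $T=t$ gives
$$\gamma_R:=\sup_{t\ge0}\|\Pi_-\vec u(t)\|\le\|\vec u(0)\|_{r>R}+N_R(Pu)\to0\qquad(R\to\infty).$$

**Step 1: the set $\{u(t):t\ge0\}$ is precompact in $L^6$.** Suppose not. By (E) and Proposition 12, there is a frame with $t_n\ge0$, $x_n$ bounded, $\lambda_n\to0$ and $m(u(t_n);x_n,\lambda_n)\ge\epsilon>0$. Continuity of $u$ in $L^6$ forces $t_n\to\infty$.

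Let $c$ be the constant in Lemma 10. Choose $R>1+\sup|x_n|$ large, and then $T$ large, so that
$$\gamma_R+M\|Z(T)\|<c\epsilon.$$
By Proposition 11, Lemma 10 applies on $[t_n-T,t_n]$. The resulting wave has $\|\vec\phi_n(t_n)\|_{r>R}\to0$, and hence $\Pi_\pm\vec\phi_n(t_n)\to0$. Therefore
$$c\epsilon\le\liminf_n\big\langle\Pi_0S(T)\vec u(t_n-T),\vec\phi_n(t_n)\big\rangle\le M\|Z(T)\|+\gamma_R,$$
which is a contradiction.

Since $u_t$ is bounded in $L^2$, Arzelà–Ascoli shows that the translates $u(t+\cdot)$, $t\ge0$, are precompact in $C([0,T];L^6)$ for each $T$. By Proposition 11, (A) and (2.1), they are precompact in $L^5([0,T];L^{10})$. Thus the translates of $Pu$ are precompact in $L^1([0,T];L^2)$.

**Step 2: removing the radiation.** Put $\vec u_L(t)=S_0(t)w_+$, and let $R\ge4R_2$. The projection $\Pi_+$ is also defined on $\mathcal H_0$, consistently with its definition on $\mathcal H$. Integrate (2.5) from $t$ to $+\infty$ against waves with data in $D^R_+$ at time $t$. This gives
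$$\|\Pi_+(\vec u(t)-\vec u_L(t))\|\le N_R(Pu).$$
By the translation representation, $(1-\Pi_+)\vec u_L(t)\to0$ as $t\to\infty$. So (2.4) yields, as $t\to\infty$,
$$\vec u(t)-\vec u_L(t)=\Pi_0\int_{t-T}^tS(t-s)(0,Pu(s))\,ds+O\big(N_R(Pu)+\gamma_R+\|Z(T)\|\big)+o(1).$$
By Step 1, the first term ranges over a precompact set. The error can be made arbitrarily small by choosing $R$ and then $T$. Hence the set
$$\mathcal C=\overline{\{\vec u(t)-\vec u_L(t):t\ge0\}}$$
is compact in $\mathcal H_0$.

**Step 3: identifying the limits.** The set of limit points of the continuous curve $\vec u(t)-\vec u_L(t)$ as $t\to\infty$ is nonempty, compact and connected, and the curve converges to it. Let $q$ be the limit along a sequence $t_n\to\infty$.

By Step 1, along a subsequence $u(t_n+\cdot)\to U$ in $L^5_{\rm loc}L^{10}$, and $Pu(t_n+\cdot)$ converges in $L^1_{\rm loc}L^2$. Also $\vec u_L(t_n+t)\rightharpoonup0$ for each $t$. Passing to the limit in Duhamel's formula shows that $U$ solves (1.1) on $\mathbb R$, with $\vec U(0)=q$ and $\vec u(t_n+t)\rightharpoonup\vec U(t)$.

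It follows that $\vec U(t)\in\mathcal C$ for all $t\in\mathbb R$. By Theorem 1, $U$ is a steady state $Q$, so $q=(Q,0)$. Taking $\Sigma_u$ to be the set of these steady states completes the proof. ∎
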